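\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Lemma}{Lemma}[section]

\newcommand{\proof}{{\bf Proof.}\hskip2mm}
\newcommand{\definition}{{\bf Definition.}\hskip2mm}
\newcommand{\qed}{$\quad\Box$\par\vskip2.7mm}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\q}{\mathfrak q}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\CSp}{\mathbf{CSp}}
\newcommand{\SO}{\mathbf{SO}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tM}{\tilde M}
\newcommand{\tZ}{\tilde Z}
\newcommand{\ddb}{i\partial\bar\partial}
\begin{document}

\title{A local criterion for the symmetry of quaternionic K\"ahler
manifolds of finite volume and negative scalar curvature}
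\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A complete quaternionic K\"ahler manifold of finite volume and negative
scalar curvature is shown to be locally symmetric as soon as an arbitrarily
small neighbourhood of one twistor line carries a nonconstant meromorphic
function, a foliation, or any other meromorphic geometric structure, of any
order, which is not determined by the contact structure. In particular, a
non-symmetric example cannot be obtained, even locally, by quaternionic
K\"ahler reduction of a symmetric space. The result follows from a universal
lower bound for the spectrum of the Laplacian. The proof combines a positive
exact form on the twistor space with analytic continuation to the universal
covering.
\end{abstract}

\section{Introduction}

On a compact spin quaternionic K\"ahler manifold $M^{4m}$ of scalar curvature
$\kappa>0$, the eigenvalues of the Dirac operator obey the bound
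\begin{equation}
  \lambda^2\geq\frac{m+3}{m+2}\,\frac{\kappa}{4}\,,
\end{equation}
see Kramer \cite{Kramer} and Kramer, Semmelmann and Weingart \cite{KSW1}.
The paper \cite{Kramer} ends by asking for the limiting manifolds, and the
answer turned out to be the quaternionic projective space alone \cite{KSW2}.
Behind results of this kind stands a larger question: is there any compact
quaternionic K\"ahler manifold with $\kappa\neq0$ which is not locally
symmetric? For $\kappa>0$ LeBrun and Salamon \cite{LS} conjectured that there
is none, and proofs have recently appeared \cite{OAI}, \cite{HLW}, \cite{Fu}.

For $\kappa<0$ the question is open, also for complete manifolds of finite
volume. Complete non-symmetric metrics exist in abundance \cite{LeBrun2}, and
Cort\'es, R\"oser and Thung \cite{CRT}, \cite{Cortes} have found some with
one end of finite volume. But their total volume is infinite. A natural plan
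is to take one of the many explicit local metrics, for instance a
quaternionic K\"ahler reduction \cite{GL}, and to close it up. For $\kappa>0$
reduction yields many compact orbifolds which are not locally symmetric.

It will be shown here that for $\kappa<0$ this plan cannot succeed, for a
very general reason. Let $\pi:Z\to M$ be the twistor space and $D\subset TZ$
its holomorphic contact distribution, and put $Z_U=\pi^{-1}(U)$. As usual,
for $m=1$ a quaternionic K\"ahler manifold is an anti-self-dual Einstein
manifold. All manifolds are connected.

\begin{Theorem}\label{main}
Let $M^{4m}$, $m\geq1$, be a complete quaternionic K\"ahler manifold of
finite volume with $\kappa<0$. The following are equivalent, where $U$ stands
for a nonempty connected open subset of $M$.
\begin{enumerate}
\item[\rm(i)] $M$ is locally symmetric.
\item[\rm(ii)] Some $Z_U$ carries a nonconstant meromorphic function.
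\item[\rm(iii)] Some $Z_U$ carries a meromorphic distribution other than
$0$, $D$ and $TZ$.
\item[\rm(iv)] Some $Z_U$ carries a nontrivial meromorphic geometric
structure.
\end{enumerate}
\end{Theorem}

Geometric structures are defined in Section \ref{prelim}. They include tensor
fields, foliations, webs, and affine or projective connections, all with
arbitrary poles. The trivial ones are those which every contact manifold
possesses. The set $U$ may be arbitrarily small, and nothing is assumed about
the sectional curvature or the ends of $M$.

\begin{Corollary}\label{cor}
Let $M$ be as in Theorem \ref{main} and not locally symmetric. Then no open
subset of $M$ is a quaternionic K\"ahler reduction of a Wolf space or of one
of its noncompact real forms, definite or not, by any Lie algebra of Killing
fields. Moreover, no open subset carries a compatible hypercomplex structure,
a nonzero Killing field, or a nonzero solution of the twistor equation on
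$S^kH$ for some $k\geq1$.
\end{Corollary}

Theorem \ref{main} is a consequence of a spectral estimate. Let
$\lambda_0(M)$ be the infimum of $\int|d\chi|^2/\int\chi^2$ over all nonzero
smooth functions with compact support. It vanishes if $M$ is complete and of
finite volume.

\begin{Theorem}\label{bound}
Let $M^{4m}$ be a complete quaternionic K\"ahler manifold with $\kappa<0$
which is not locally symmetric. If some $Z_U$ carries a nontrivial
meromorphic geometric structure, then
\begin{equation}
  \lambda_0(M)\geq\frac{|\kappa|}{2(m+2)}\,.
\end{equation}
\end{Theorem}

The closest earlier results known to me concern global objects or symmetries.
Divisors and meromorphic functions on the whole of a compact twistor space
were studied by Poon \cite{Poon} and Pontecorvo \cite{Pontecorvo}. Corlette's
Bochner formula \cite{Corlette} yields local symmetry from suitable
representations of the fundamental group, and B\"ohm and Lafuente \cite{BL}
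treat negative Einstein manifolds with a cocompact connected unimodular group
of isometries. The statement on Killing fields in Corollary \ref{cor} is
close to these two works. What is new in Theorem \ref{main} is that the
hypothesis is local, nonlinear and of arbitrary order, and involves no
symmetry.

Several classical ideas enter the proof. Section \ref{fields} adapts
Beauville's use of the moment map on contact Fano manifolds \cite{Beauville}.
Section \ref{functions} uses the counting argument of Siegel \cite{Siegel}
and Andreotti \cite{Andreotti}. The notion of a geometric structure is
Gromov's \cite{Gromov}, and its use on manifolds without meromorphic
functions follows Dumitrescu \cite{Dumitrescu}.

The question whether non-symmetric examples exist is not decided here. It is
reduced to the existence of one meromorphic function near one twistor line.

\section{The bundles $P$ and $Z$, geometric structures}\label{prelim}

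The metric is scaled so that $\kappa=-4m(m+2)$. As in \cite{Kramer}, let $P$
be the $\SO(3)$-bundle of admissible triples $(J_1,J_2,J_3)$. It carries the
horizontal 2-forms $\varphi_a=g(J_a\cdot,\cdot)$, their horizontal Hodge
duals $*\varphi_a$, the pull-back $\vol$ of the volume form of $M$, and
connection forms $\alpha_a$. The latter are normalized by
$\nabla J_a=\alpha_cJ_b-\alpha_bJ_c$ for cyclic $(a,b,c)$. Then
\cite[Ch.~14]{Besse}
\begin{equation}\label{structure}
  d\alpha_a=\varphi_a-\alpha_b\wedge\alpha_c\,,\qquad
  d(*\varphi_a)=\alpha_c\wedge*\varphi_b-\alpha_b\wedge*\varphi_c\,.
\end{equation}
The sign of $\varphi_a$ in the first equation expresses $\kappa<0$.

The twistor space $Z=P/\SO(2)$ is the bundle of all $J_1$. It is a complex
manifold of dimension $n=2m+1$. The forms $\varphi_1$ and
$\omega=\alpha_2\wedge\alpha_3$ descend to semipositive $(1,1)$-forms on $Z$,
positive on horizontal and on vertical vectors respectively. The following
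facts are standard \cite{Salamon}, \cite[Ch.~13, 14]{Besse}, \cite{LeBrun1}.
\begin{enumerate}
\item[(T1)] The horizontal distribution $D$ is a holomorphic contact
distribution. Let $\theta:TZ\to L=TZ/D$ be the projection. Each fibre
$C=\pi^{-1}(x)$ is a rational curve with $L|_C\cong\cO(2)$ and normal bundle
$N_C\cong D|_C\cong\cO(1)^{2m}$, and $H^0(C,N_C)=T_xM\otimes\C$.
\item[(T2)] Locally over $M$ one has $TM\otimes\C=E\otimes H$ with $E$ of
rank $2m$, and $D\cong\pi^*E\otimes L^{1/2}$. The Chern connection of
$\pi^*E$ is the pull-back of the Levi-Civita connection. Its curvature $F$ is
a horizontal 2-form orthogonal to the $\varphi_a$. As a section of
$S^2E^*\otimes S^2E^*$ it is the sum of an $\Sp(m)$-invariant tensor and a
tensor $W\in S^4E^*$. If $W=0$, then $M$ is locally symmetric.
\item[(T3)] Over any $Z_U$, the map $\theta$ identifies the holomorphic
contact vector fields with the holomorphic sections of $L$. These vector
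fields are the complex linear combinations of lifts of Killing fields.
\end{enumerate}

The structure group of $D$ is the group $\CSp$ of conformally symplectic
transformations of $\C^{2m}$. A rational representation $V$ of $\CSp$ defines
a holomorphic bundle $D_V$. If the centre acts by scalars, then $D_V$ is,
locally over $M$, the product of $\pi^*E_V$ with a line bundle, where $E_V$
is associated with $E$. The one-dimensional representations give the powers
of $L$.

\begin{Lemma}\label{local}
Suppose that $M$ is not locally symmetric, and let $V$ be irreducible.
\begin{enumerate}
\item[\rm(a)] $\pi^*E_V$ has no proper nonzero parallel subbundle over any
connected open subset of $Z$.
\item[\rm(b)] Holomorphic endomorphisms of $D_V$ over $Z_U$ are constant
scalars. In particular, holomorphic functions on $Z_U$ are constant.
\item[\rm(c)] $\theta$ has no holomorphic right inverse over $Z_U$.
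\end{enumerate}
\end{Lemma}
\proof
The metric is Einstein, hence real analytic, so all open subsets of $M$ have
the same holonomy algebra. The holonomy algebra of $E$ is
$\mathfrak{sp}(m)$. For $m\geq2$ this follows from Berger's theorem, since
$M$ is locally irreducible \cite[Ch.~14]{Besse}. For $m=1$ a smaller algebra
would make $M$ locally K\"ahler for the opposite orientation, Einstein and
Bochner-flat, and so locally symmetric. A parallel subbundle of $\pi^*E_V$ is
locally a pull-back, and $V$ is irreducible under $\mathfrak{sp}(m)$. This
proves (a).

The bundle ${\rm End}\,D_V=\pi^*{\rm End}\,E_V$ is trivial on the fibres. A
holomorphic section is therefore the pull-back of a section $S$ such that
$\nabla S$ has type $(1,0)$ for both $J_1$ and $-J_1$. So $S$ is parallel,
and (b) follows from Schur's lemma.

As $TZ|_C\cong\cO(2)\oplus\cO(1)^{2m}$, a holomorphic right inverse of
$\theta$ would have vertical image. The fibres would be leaves of a regular
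holomorphic foliation, and their normal bundles would be flat. This
contradicts (T1). \qed

A \emph{meromorphic subbundle} of a holomorphic vector bundle is a
meromorphic section of one of its Grassmann bundles, or equivalently a
saturated coherent subsheaf. Sums, intersections, kernels and images of such
objects are formed at generic points and are again meromorphic subbundles. An
infinite sum or intersection equals a finite one, for reasons of rank. A
meromorphic subbundle of $TZ$ is called a meromorphic distribution.

Let $G_r$ be the algebraic group of $r$-jets at $0$ of contact
transformations of $\C^n$ fixing $0$. The $r$-jets of Darboux charts form a
holomorphic principal $G_r$-bundle $R_r\to Z$.

\vskip2mm
\definition
A \emph{meromorphic geometric structure} on $Z_U$ is a meromorphic line
subbundle of $R_r\times_{G_r}V$, for some $r$ and some rational
representation $V$ of $G_r$. It is \emph{trivial} if it is the subbundle
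associated with a $G_r$-invariant line in $V$.
\vskip2mm

A meromorphic section $s$ of $R_r\times_{G_r}V$ defines the structure spanned
by $(1,s)$, for the representation $\C\oplus V$. It is trivial only if $s$ is
given by an invariant vector. Thus nonconstant functions and nonzero sections
of $L^k$, $k\neq0$, are nontrivial structures. A distribution of rank $p$
defines a line in $\Lambda^pTZ$, which is trivial only for $0$, $D$ and $TZ$.

\section{A positive exact form on $Z$}

The form
\begin{equation}
  \eta=\alpha_2\wedge*\varphi_2+\alpha_3\wedge*\varphi_3
\end{equation}
descends to $Z$. From (\ref{structure}) and
$\varphi_a\wedge*\varphi_a=2m\,\vol$ one obtains
\begin{equation}\label{deta}
  d\eta=4m\,\vol+2\,\omega\wedge*\varphi_1\,.
\end{equation}
Both summands are semipositive. This is the place where the sign of $\kappa$
matters.

\begin{Lemma}\label{pointwise}
Let $\chi$ be a smooth real function on $M$ and $\varepsilon>0$. Every
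positive $(1,1)$-current $S$ on $Z$ satisfies
\begin{equation}\label{ineq}
  S\wedge d(\chi^2\eta)\geq
  \Big(4m\chi^2-\frac4\varepsilon|d\chi|^2\Big)\,S\wedge\vol
  +(2-\varepsilon)\chi^2\,S\wedge\omega\wedge*\varphi_1\,.
\end{equation}
\end{Lemma}
\proof
The assertion is pointwise and linear in $S$, so it suffices to treat a
semipositive form of rank one. After a rotation of $(J_2,J_3)$ such a form
reads
\[
  S=(p\,\alpha_2+\gamma)\wedge(p\,\alpha_3+J_1\gamma)\,,
\]
where $p\geq0$ and $\gamma$ is a horizontal covector. In units of
$\omega\wedge\vol$ one has $S\wedge\vol=p^2$ and
$S\wedge\omega\wedge*\varphi_1=|\gamma|^2$. Only the two mixed terms of $S$
contribute to $S\wedge d\chi\wedge\eta$, each of them at most
$p\,|\gamma|\,|d\chi|$ in absolute value. By (\ref{deta}) the left-hand side
of (\ref{ineq}) is therefore at least
\[
  \chi^2(4mp^2+2|\gamma|^2)-4\,|\chi|\,|d\chi|\,p\,|\gamma|\,.
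\]
Finally, $4|\chi|\,|d\chi|\,p\,|\gamma|\leq
\varepsilon\chi^2|\gamma|^2+\frac4\varepsilon|d\chi|^2p^2$. \qed

\begin{Proposition}\label{vanishing}
Suppose that $\lambda_0(M)<2m$. Then $Z$ contains no closed complex
hypersurface. If the centre of $\CSp$ acts on $V$ by scalars, then every
meromorphic line subbundle of $D_V$ is parallel outside its singular set.
\end{Proposition}
\proof
On a small open subset of $Z$, let $s$ be a reduced defining function of the
hypersurface, or a holomorphic section of $\pi^*E_V$ which spans the line
subbundle and vanishes in codimension at least two. In the first case put
$F=0$. Since $s$ is unique up to a holomorphic unit,
\[
  T=\ddb\log|s|^2
\]
is a closed current on all of $Z$. Let
$\vartheta=\langle iFs,s\rangle/|s|^2$, a locally bounded form. The current
$S=T+\vartheta$ is positive, as one sees by letting $\delta\to0$ in
\[
  \ddb\log(|s|^2+\delta)+\frac{\langle iFs,s\rangle}{|s|^2+\delta}\geq0\,.
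\]

The form $\vartheta$ is horizontal and orthogonal to $\varphi_1$. Hence its
products with $\vol$, with $*\varphi_1$ and with $d\chi\wedge\eta$ vanish.
For $\chi$ with compact support it follows that
\begin{equation}\label{stokes}
  \int_ZS\wedge d(\chi^2\eta)=\int_ZT\wedge d(\chi^2\eta)=0\,.
\end{equation}
The push-forward $\pi_*S=\pi_*T$ is a closed current of degree zero on $M$,
so it is a constant $c\geq0$. Now (\ref{ineq}) and (\ref{stokes}) give
\[
  0\geq c\int_M\Big(4m\chi^2-\frac4\varepsilon|d\chi|^2\Big)
  +(2-\varepsilon)\int_Z\chi^2\,S\wedge\omega\wedge*\varphi_1\,.
\]
The choice $\varepsilon=2$ and the assumption on $\lambda_0$ show that $c=0$,
that is, $S\wedge\vol=0$. The choice $\varepsilon=1$ then shows
$S\wedge\omega\wedge*\varphi_1=0$. So the trace of $S$ vanishes, and $S=0$.

In the first case this contradicts the Poincar\'e--Lelong formula. In the
second case $S=i\langle\beta\wedge\beta\rangle/|s|^2$ wherever $s\neq0$,
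where $\beta$ is the part of $\nabla s$ orthogonal to $s$. Hence $\beta=0$.
\qed

With the chosen scaling, $|\kappa|/(2(m+2))=2m$. Up to the end of Section
\ref{order} the following is assumed:
\begin{quote}
(A) $M$ is complete and not locally symmetric, and $\lambda_0(M)<2m$.
\end{quote}
It has to be shown that all meromorphic geometric structures on $Z_U$ are
trivial. Let $\tM$ be the universal covering, $\tZ$ its twistor space and
$\Gamma=\pi_1(M)$, so that $Z=\tZ/\Gamma$. The word \emph{invariant} refers
to $\Gamma$ unless another group is named.

\begin{Corollary}\label{invariant}
On $\tZ$ the following holds.
\begin{enumerate}
\item[\rm(a)] A finite-dimensional invariant space of meromorphic sections of
a bundle pulled back from $Z$ consists of holomorphic sections.
\item[\rm(b)] For irreducible $V$, the only invariant meromorphic subbundles
of $D_V$ are $0$ and $D_V$.
\item[\rm(c)] The only invariant meromorphic distributions are $0$, $D$ and
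$T\tZ$. In particular, an integrable one is $0$ or $T\tZ$.
\end{enumerate}
\end{Corollary}
\proof
(a) The union of all polar sets is the union of the polar sets of a basis. If
it were nonempty, it would descend to a closed hypersurface in $Z$.

(b) An invariant subbundle of rank $p$ defines a meromorphic line subbundle
of $\Lambda^pD_V$ on $Z$. By Proposition \ref{vanishing} it is parallel on an
open set, and Lemma \ref{local}(a) applies.

(c) By (b), an invariant distribution contains $D$ or meets it in $0$. In the
second case it is zero or defines an invariant meromorphic right inverse of
$\theta$. The latter is holomorphic by (a) and excluded by Lemma
\ref{local}(c). \qed

\section{Continuation to the universal covering}

\begin{Lemma}\label{levi}
Let $f$ be a smooth real function without critical points on an open subset
of $M$. Then the level sets of $\rho=f\circ\pi$ have an indefinite Levi form
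at every point.
\end{Lemma}
\proof
The form $d^c\rho$ vanishes on vertical vectors. On the horizontal lift $X^*$
of a vector field $X$ it takes the value $-df(J_1X)$. Let $v$ be the vertical
vector at $J_1$ which points towards $J_2$. The bracket of a vertical field
with $X^*$ is vertical, so
\[
  dd^c\rho(v,X^*)=-df(J_2X)\,.
\]
For $X=J_2\,{\rm grad}f$ this equals $|df|^2\neq0$, and both $v$ and $X^*$
lie in the complex tangent space of the level set. Since $\rho$ is constant
on the fibre, $v$ is a null vector of the Levi form. A Hermitian form with a
null vector outside its kernel is indefinite. \qed

\begin{Proposition}\label{extension}
Every meromorphic geometric structure defined near one fibre of $\tZ$ extends
to $\tZ$.
\end{Proposition}
\proof
Let the structure be defined over the open ball $B(x,t)$, where $t$ is
smaller than the injectivity radius at $x$. In a local trivialization it is
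given by finitely many meromorphic functions. By Levi's theorem \cite{Siu},
meromorphic functions extend across a boundary point at which the Levi form
has a negative eigenvalue. By Lemma \ref{levi} this applies at every point
over $\partial B(x,t)$.

Choose the neighbourhoods as products in a collar of the boundary. Then each
component of an overlap meets the inner side, so the local extensions agree.
By compactness the structure extends over a larger ball. Hence it extends
over the ball whose radius is the injectivity radius at $x$.

The injectivity radius is positive and continuous, and extensions are unique.
So the germs of structures along the fibres form a locally constant sheaf on
$\tM$. As $\tM$ is simply connected, this sheaf is constant. \qed

The extension need not be invariant, so Corollary \ref{invariant} does not
apply to it. The next three sections deal with this difficulty. They use the
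following finiteness property.

\begin{Lemma}\label{count}
If a holomorphic line bundle $A$ on $\tZ$ has a nonzero section, then its
degree $d$ on the fibres is nonnegative, and
$\dim H^0(\tZ,A)\leq\binom{d+n}{n}$.
\end{Lemma}
\proof
Let $z$ lie on the fibre $C$. The bundle $N_C(-z)$ is trivial, so the
deformations of $C$ through $z$ fill an open set. A section which vanishes at
$z$ to order greater than $d$ vanishes on all these curves, and hence
identically. \qed

\section{Holomorphic vector fields}\label{fields}

\begin{Proposition}\label{nofields}
Every holomorphic vector field on $\tZ$ is zero.
\end{Proposition}
\proof
Let $\g=H^0(\tZ,L)$ be the Lie algebra of contact vector fields. It suffices
to show $\g=0$. Indeed, all holomorphic vector fields then lie in $D$. They
span an invariant integrable distribution, which is zero by Corollary
\ref{invariant}(c).

Suppose $\g\neq0$. By Lemma \ref{count} it has finite dimension, and $\Gamma$
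acts on it by automorphisms. Let $X$ be the complement of the zero section in
$L^{-1}\subset T^*\tZ$, a holomorphic symplectic manifold. The elements of
$\g$ are fibrewise linear functions on $X$. Their Hamiltonian fields lift the
contact fields, and evaluation is an equivariant moment map $\mu:X\to\g^*$.

\emph{Step 1. $\g$ is semisimple and spans $TX$ at generic points.}
Let $\mathfrak a\neq0$ be an invariant ideal. It spans an invariant
integrable distribution on $\tZ$, which must be $T\tZ$. Its Hamiltonian
fields thus span a meromorphic subbundle of $TX/\C^*$ of corank at most one.

If the corank were one, this subbundle would project isomorphically onto
$T\tZ$. It would also contain its symplectic orthogonal, a line. The image of
that line would be an invariant distribution of rank one, contrary to
Corollary \ref{invariant}(c). So $\mathfrak a$ spans $TX$ generically. An
abelian ideal spans isotropic subspaces, so $\mathfrak a$ is not abelian.
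The last nonzero term in the derived series of a nonzero radical would be an
invariant abelian ideal. Hence $\g$ is semisimple.

\emph{Step 2. The image of $\mu$.}
Identify $\g^*$ with $\g$. The set $X_0$ on which $\g$ spans $TX$ is the
complement of a proper analytic subset, and so it is connected. The kernel of
$d\mu$ is the symplectic orthogonal of the span of $\g$. Therefore $\mu$ maps
$X_0$ locally biholomorphically into a single adjoint orbit $O$.

Fix a point of $X_0$, with images $z\in\tZ$ and $e\in O$. The Euler field is
mapped to $e$, so $e\in[\g,e]$ and $e$ is nilpotent. Choose an
$\mathfrak{sl}_2$-triple $(e,h,f)$ and let $\g=\bigoplus\g_j$ be the
eigenspace decomposition of ${\rm ad}\,h$. The parabolic subalgebra
$\q=\g_{\geq0}$ depends only on the line $\C e$, and
$[\q,e]=\g_{\geq2}$, see \cite[Ch.~3]{CM}.

The assignment $z\mapsto\q$ is a $\Gamma$-equivariant meromorphic map from
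$\tZ$ to a Grassmannian of $\g$. It is not constant, since $\q\neq\g$. The
kernel of its differential is an invariant integrable distribution, hence
zero. At $z$ this kernel is $[\q,e]/\C e$. It follows that
\begin{equation}
  \g_{\geq2}=\C e\,,\qquad T_z\tZ=\g/\q=\C f\oplus\g_{-1}\,.
\end{equation}
The contact form at $z$ is given by pairing with $e$, so $D_z=\g_{-1}$.

\emph{Step 3. $\tM$ is homogeneous.}
Let $C=\pi^{-1}(x)$ be the fibre through $z$. It is transverse to $D$, so
$T_zC$ is spanned by a vector $v\in f+\g_{-1}$. Every element of $\g$ induces
a section of $N_C$, and all values at $z$ occur. An element $\xi\in\g_1$
vanishes at $z$, and its derivative along $v$ is $\pm[\xi,f]$ modulo $\q$.
These derivatives fill $\g_{-1}\cong(N_C)_z$.

A section of $\cO(1)^{2m}$ is determined by its value and its derivative at
one point. So the map $\g\to H^0(C,N_C)=T_x\tM\otimes\C$ is onto. By (T3) the
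Killing fields span $T_x\tM$. As $\tM$ is complete, it is homogeneous under a
semisimple group.

A quaternionic K\"ahler manifold with $m\geq2$ and a transitive unimodular
group of isometries is symmetric \cite{AC}. So is every simply connected
homogeneous Einstein 4-manifold \cite{Jensen}. This contradicts (A). \qed

\section{Meromorphic functions}\label{functions}

The regularization theorem of Weil will be used in the following form
\cite{Weil}, \cite[\S2]{Cantat}. \emph{If a group of birational
transformations of a complex projective variety has graphs of bounded degree,
then it is birationally conjugate to a group of automorphisms of a smooth
projective variety $Y$ which meets only finitely many components of
${\rm Aut}(Y)$.}

\begin{Proposition}\label{nofunctions}
Every meromorphic function on $\tZ$ is constant.
\end{Proposition}
\proof
Let $K$ be the field of meromorphic functions and suppose $K\neq\C$. The
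common kernel of all $df$, $f\in K$, is an invariant integrable distribution,
hence zero. So there are $x_1,\dots,x_n\in K$ with
$dx_1\wedge\dots\wedge dx_n\neq0$. They are algebraically independent.

For $f\in K$ let $\deg f$ be the degree on the fibres of the line bundle of
its polar divisor. This number is preserved by $\Gamma$. Put
$d_0=\sum_j\deg x_j$ and $l=d_0^{\,n}$. The polynomials of total degree at
most $k$ in $x$ and of degree at most $l$ in a further variable form a space
of dimension $(l+1)\binom{k+n}{n}$. Evaluated at $(x,f)$, they give sections
of one line bundle of degree $kd_0+l\deg f$. Comparison of the leading terms
shows that
\begin{equation}
  (l+1)\binom{k+n}{n}>\binom{kd_0+l\deg f+n}{n}
\end{equation}
for some $k$ which depends only on $\deg f$. By Lemma \ref{count}, $f$
satisfies a nontrivial relation $Q(x,f)=0$. Its degree in $f$ is at most $l$,
and its total degree is bounded in terms of $\deg f$.

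By the theorem of the primitive element, $K$ is finite over $\C(x)$. So $K$
is the function field of an affine variety $Y_0\subset\C^N$ whose coordinates
$y_1,\dots,y_N$ include the $x_j$. The group $\Gamma$ acts birationally on
$Y_0$.

For $\gamma\in\Gamma$ the functions $\gamma^*y_j$ satisfy relations
$Q_{j,\gamma}(x,\gamma^*y_j)=0$ whose degrees are bounded independently of
$\gamma$. The set
\[
  \{(y,w)\in Y_0\times\C^N:\ Q_{j,\gamma}(x(y),w_j)=0\ \hbox{ for all }j\}
\]
has finite generic fibres over $Y_0$, so the graph of $\gamma$ is one of its
irreducible components. By B\'ezout's theorem the graphs have bounded degree.
Hence $K=\C(Y)$ with $Y$ as in Weil's theorem.

The Lie algebra of ${\rm Aut}(Y)$ is a finite-dimensional invariant space of
derivations of $K$. Each derivation $\delta$ is induced by a unique
meromorphic vector field on $\tZ$, namely
$\sum_j\delta(x_j)\,\partial/\partial x_j$. These fields are holomorphic by
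Corollary \ref{invariant}(a), and zero by Proposition \ref{nofields}. So
${\rm Aut}(Y)$ is discrete, and $\Gamma$ acts on $K$ through a finite group.

Consequently $K$ contains a nonconstant invariant function. It is holomorphic
by Corollary \ref{invariant}(a), in contradiction to Lemma \ref{local}(b).
\qed

The invariance can now be removed from Corollary \ref{invariant}.

\begin{Corollary}\label{simple}
On $\tZ$ the following holds.
\begin{enumerate}
\item[\rm(a)] Every meromorphic section of a bundle pulled back from $Z$ is
holomorphic. For $k\neq0$ the bundle $L^k$ has no nonzero meromorphic
section.
\item[\rm(b)] For irreducible $V$, the only meromorphic subbundles of $D_V$
are $0$ and $D_V$.
\end{enumerate}
\end{Corollary}
\proof
(a) Take a maximal family of meromorphic sections which are independent at
generic points. Every other meromorphic section is a combination of these
with meromorphic, hence constant, coefficients. So the space of all
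meromorphic sections has finite dimension, and Corollary \ref{invariant}(a)
applies. A nonzero meromorphic section of $L^k$ and its inverse would both be
holomorphic, whereas $L^k$ has degree $2k$ on the fibres.

(b) Let $S$ be a nonzero meromorphic subbundle of minimal rank. Choose a
maximal family of translates $S,\gamma_1S,\dots,\gamma_pS$ whose sum is
direct. Every further translate meets this sum nontrivially, and by
minimality it lies in the sum. So the sum is invariant and equals $D_V$. The
projection onto $S$ along the other summands is a meromorphic endomorphism of
$D_V$. By (a) and Lemma \ref{local}(b) it is a scalar, so $S=D_V$. \qed

\section{Structures of arbitrary order}\label{order}

Fix $r\geq2$ and put $G=G_r$. A structure of lower order is also one of order
$r$. The action on the contact hyperplane at $0$ gives $G=\CSp\ltimes N$ with
$N$ unipotent. Let $\Sigma_k$ be the irreducible representation of the
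symplectic group on homogeneous polynomials of degree $k$ on $\C^{2m}$. The
following well-known fact reduces all orders to order two.

\begin{Lemma}\label{generate}
As a representation of the symplectic group, $N/[N,N]$ is a quotient of
$\Sigma_3\oplus\Sigma_1$.
\end{Lemma}
\proof
Formal contact vector fields correspond to power series on
$\C\times\C^{2m}$. If $t$ is the first coordinate, $\mathcal E$ the Euler
operator of $\C^{2m}$ and $\{\,,\}$ its suitably normalized Poisson bracket,
then
\[
  [f,g]=(2f-\mathcal Ef)\,\partial_tg-\partial_tf\,(2g-\mathcal Eg)+\{f,g\}\,.
\]
The Lie algebra of $N$ is a quotient of $\bigoplus_{j\geq1}\mathfrak c_j$,
where $\mathfrak c_j=\bigoplus_{2a+b=j+2}t^a\Sigma_b$. In particular
$\mathfrak c_1=\Sigma_3\oplus t\Sigma_1$, and it suffices to show
$[\mathfrak c_1,\mathfrak c_j]=\mathfrak c_{j+1}$.

The left-hand side contains $\{\Sigma_3,\Sigma_{j+2}\}$, which is nonzero and
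therefore equals $\Sigma_{j+3}$. The remaining summands are obtained by
induction on the power of $t$ from
\[
  [t\ell,t^au]=(a+b-2)\,t^a\ell u+t^{a+1}\{\ell,u\}\,,\qquad
  \ell\in\Sigma_1,\ u\in\Sigma_b\,.
\]
This proves the lemma. \qed

Two affine bundles correspond to the two summands. Both are associated with
$R_r$, through affine actions of $G$ whose linear parts factor through
$\CSp$.

The first, $\mathcal A_1$, is the bundle of right inverses of $\theta$. It is
modelled on $L^{-1}\otimes D$, which has type $\Sigma_1$.

For the second, consider the principal bundle of $D$ with structure group
$\CSp/\C^*$. Its connections are the sections of a holomorphic affine bundle
modelled on $T^*Z\otimes\mathfrak{sp}(D)$, see \cite{Atiyah}. Let
$\mathcal A_3$ be the quotient of this affine bundle by the kernel of
restriction followed by symmetrization,
\begin{equation}
  \sigma:\ T^*Z\otimes\mathfrak{sp}(D)\to D^*\otimes S^2D^*\otimes L
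  \to S^3D^*\otimes L\,.
\end{equation}
It is modelled on $S^3D^*\otimes L$, which has type $\Sigma_3$.

\begin{Lemma}\label{affine}
Neither $\mathcal A_1$ nor $\mathcal A_3$ has a meromorphic section over
$\tZ$.
\end{Lemma}
\proof
An affine bundle is a bundle of affine hyperplanes in a vector bundle. By
Corollary \ref{simple}(a) a meromorphic section is therefore holomorphic. For
$\mathcal A_1$ this is excluded by Lemma \ref{local}(c).

The Chern connection of $\pi^*E$ defines a smooth section of $\mathcal A_3$.
Its difference from a holomorphic section would be a smooth section $\phi$ of
$S^3D^*\otimes L$ with $\bar\partial\phi=\pm\sigma(F)$, where $\sigma$ acts
on the $(1,0)$-argument and the values of $F$. Since $F$ is horizontal,
$\phi$ is holomorphic on each fibre. There $S^3D^*\otimes L$ is a sum of
copies of $\cO(-1)$. So $\phi=0$ and $\sigma(F)=0$.

In terms of (T2), $\sigma(F)$ is the symmetrization of $F$ in three of its
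four arguments. This operation fixes $W$. It annihilates the invariant part
of $F$, because $E^*\otimes S^3E^*$ contains no $\Sp(m)$-invariant vector.
Hence $W=0$, contrary to (A). \qed

{\bf Proof of Theorem \ref{bound}.}\hskip2mm
Assume (A), and let a meromorphic geometric structure be given on $Z_U$. Lift
it over a small ball in $\tM$ and extend it by Proposition \ref{extension}.
One obtains a $G$-equivariant meromorphic map $s$ from the total space of
$R_r$ over $\tZ$ to some $\PP(V)$.

The Zariski closure $B$ of its image is irreducible and $G$-stable. A
$G$-invariant rational function on $B$ pulls back to a meromorphic function
on $\tZ$, so it is constant. By Rosenlicht's theorem \cite{Rosenlicht}, $B$
contains a dense open orbit $G/G'$, and $s$ takes its generic values there.
It has to be shown that $G'=G$. Note that every $G'$-fixed point in a
projective or affine $G$-space yields, by composition with $s$, a meromorphic
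section of the associated bundle.

Suppose first that $G'N\neq G$. By Chevalley's theorem the image of $G'$ in
$\CSp$ is the stabilizer of a line $\ell$ in a sum $\bigoplus V_j$ of
irreducible representations. This gives a meromorphic line subbundle of
$\bigoplus D_{V_j}$. By Corollary \ref{simple}(b) its components vanish
whenever $\dim V_j>1$. The ratio of two remaining nonzero components is a
meromorphic section of some $L^k$, so $k=0$. Thus $\ell$ lies in a subspace
on which $\CSp$ acts by scalars. Its stabilizer is all of $\CSp$, a
contradiction.

Suppose next that $G'N=G$ but $G'\neq G$. Then $G'\cap N\neq N$. As $N$ is
nilpotent, the image of $G'\cap N$ in $N/[N,N]$ is a proper
subrepresentation. By Lemma \ref{generate} there is a $k\in\{1,3\}$ such that
this image does not contain $\Sigma_k$.

On the model fibre of $\mathcal A_k$ the group $N$ acts by translations,
through an equivariant map $N/[N,N]\to\Sigma_k$. By Schur's lemma $G'\cap N$
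acts trivially. So $G'$ acts through the reductive group
$G'/(G'\cap N)\cong\CSp$ and has a fixed point. This gives a meromorphic
section of $\mathcal A_k$, contrary to Lemma \ref{affine}.

Hence $G'=G$. So $B$ is a fixed point, and the structure is trivial. \qed

\section{Finite volume and quaternionic K\"ahler reduction}

{\bf Proof of Theorem \ref{main}.}\hskip2mm
If $M$ is locally symmetric, then $\tZ$ is an open subset of a projective
variety \cite{Wolf}, so (ii) holds. If $f$ is a nonconstant meromorphic
function, then $\ker df$ is integrable and of corank one, which gives (iii).
That (iii) implies (iv) was noted in Section \ref{prelim}. Finally
$\lambda_0(M)=0$, so (iv) implies (i) by Theorem \ref{bound}. \qed

The twistor description of a reduction is as follows \cite{GL}, \cite{HKLR},
\cite{Swann}. The twistor space of a Wolf space, or of one of its real forms,
is an open subset of the projectivized minimal nilpotent orbit
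$Y\subset\PP(\hat\g)$ of a complex simple Lie algebra $\hat\g$. Let
$\h\subset\hat\g$ be the complexification of the Lie algebra by which one
reduces, and put
\[
  Y_0=\{[y]\in Y:\ \langle y,\h\rangle=0\}\,.
\]
The reduction is taken at a zero of the moment map where the action is
infinitesimally free and the orbit is nondegenerate. Along the twistor line
over this point $Y_0$ is smooth, and its cone is coisotropic with
characteristic foliation given by $\h$. The twistor space of the reduction is
the local leaf space of $\h$ on $Y_0$, and its contact line bundle is induced
by $\cO_Y(1)$.

\vskip2mm
{\bf Proof of Corollary \ref{cor}.}\hskip2mm
Suppose that $U\subset M$ is such a reduction. Let $Y_1$ be the irreducible
component of $Y_0$ through the twistor line, and let $\bar\h$ be the
algebraic hull of $\h$. Since $[\bar\h,\bar\h]\subset\h$, the connected
algebraic group of $\bar\h$ preserves $Y_1$. For the same reason the section
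$\langle\,\cdot\,,\xi\rangle$ of $\cO_{Y_1}(1)$ is $\h$-invariant for every
$\xi\in\bar\h$.

If one of these sections is nonzero, it descends to a nonzero section of $L$
near a twistor line of $U$. If all of them vanish, their Hamiltonian fields
are tangent to the characteristic foliation, so $\bar\h$ and $\h$ have the
same orbits near the twistor line. By Rosenlicht's theorem $Y_1$ then has
$2m+1$ independent invariant rational functions, and these descend. In both
cases $M$ is locally symmetric by Theorem \ref{main}, a contradiction.

A compatible hypercomplex structure on $U$ gives a nonconstant holomorphic
map $Z_U\to\PP^1$. A Killing field gives a section of $L$. A solution of the
twistor equation on $S^kH$ gives a holomorphic section of $L^{k/2}$
\cite{Salamon}, whose square is a section of $L^k$. All of these are excluded
by Theorem \ref{main}. \qed

\section{What remains open?}

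By Theorem \ref{main}, the analogue of the LeBrun--Salamon conjecture for
$\kappa<0$ and finite volume is equivalent to the statement that a
nonconstant meromorphic function always exists near a twistor line. For
$\kappa>0$ such functions come from the ampleness of $L$. For $\kappa<0$ they
cannot be global, by Proposition \ref{vanishing}, and I know no way to
produce them on $\tZ$.

In the other direction, a counterexample would need a construction which
leaves no meromorphic trace on the twistor space besides the contact
structure. This rules out reductions of symmetric spaces and all metrics with
a local Killing field, but not existence proofs by analysis. It is also left
open whether the metric of a counterexample could have algebraic coefficients
in some chart, because an algebraic metric is not known to have meromorphic
functions on its twistor space.

\end{document}
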